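# THE SET OF DOUBLE POINTS OF PLANAR BROWNIAN MOTION IS TOTALLY DISCONNECTED

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal D_2$ be the set of points that a planar Brownian motion visits more than once. This set carries the self-intersection local times of every order and has Hausdorff dimension 2. We prove that it is almost surely totally disconnected, which settles an open problem in the book of Mörters and Peres. The same is true of the intersection of two independent planar Brownian paths.

Subject classifications: Primary 60J65; Secondary 60G17, 60J55, 60G60

Key words: double points, intersection local time, total disconnectedness, Gaussian free field, loop soup

## 1. Introduction

Let $W_t$ be a planar Brownian motion, and for $k\ge2$ set
$$\mathcal D_k=\{y:\ y=W_{t_1}=\cdots=W_{t_k}\ \text{ for some }0\le t_1<\cdots<t_k\}.$$
This is the set measured by the self-intersection local time of order $k$, which is formally
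$$\int_{0\le t_1<\cdots<t_k\le t}\ \prod_{i=2}^k\delta_0(W_{t_i}-W_{t_{i-1}})\,dt_1\cdots dt_k.\tag{1.1}$$
A *continuum* is a compact connected set with more than one point. A set is *totally disconnected* if none of its connected subsets has more than one point. A nonempty set has *topological dimension zero* if its topology has a base of relatively open and closed sets. This implies that it is totally disconnected.

Dvoretzky, Erdős and Kakutani [7] proved that every $\mathcal D_k$ is nonempty. Taylor [21] showed that it has Hausdorff dimension 2, and Le Gall [14] found its exact Hausdorff measure. The renormalization of (1.1) began with Varadhan [22] and was developed by Dynkin [8] and Bass and Khoshnevisan [4], among others. Bass and Rosen [5] showed that the renormalized variables are approximated almost surely, at a polynomial rate, by their random walk counterparts.

These results concern the size of $\mathcal D_k$. Much less is known about its topology. Whether $\mathcal D_2$ is totally disconnected is one of the selected open problems in Mörters and Peres [18]. In three dimensions the double points have zero length, which answers the question. In the plane no such argument is available, and we know of no earlier proof for any value of $k$.

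**Theorem 1.1.** *Almost surely $\mathcal D_2$ has topological dimension zero. In particular, $\mathcal D_k$ is totally disconnected for every $k\ge2$. If $W^1$ and $W^2$ are independent planar Brownian motions with arbitrary starting points, then $W^1[0,\infty)\cap W^2[0,\infty)$ also has topological dimension zero, a.s.*

The closest earlier results on the Brownian path seem to be those of Pemantle [19], who showed that it contains no line segment, and of Kiefer and Mörters [11], who computed the dimension of the double points on its frontier. For the Gaussian free field, Aru, Papon and Powell [3] proved that the thick points are totally disconnected. Aru, Garban and Sepúlveda [1] discovered that exit sets from a ball degenerate when the field has two or more components. Proposition 4.1 below is a statement of this last kind for a quadrant.

Here is the idea of the proof. By the isomorphism theorem, two independent paths can be placed in the positive sets of two independent free fields $\phi_1,\phi_2$. We explore both positive sets, advancing only where both are present. A continuum common to the two paths would make this exploration macroscopic. In the unexplored region the conditional means of the fields are nonnegative harmonic functions, so by Fatou's theorem they have limits at a typical boundary point $x$. Choose rationals $q_1,q_2$ close to these limits. Near $x$, each field $\phi_i-q_i$ then looks like a field with zero boundary values. Consequently, at a positive proportion of scales, no short chain of their sign clusters leads from well inside the unexplored region to its boundary.

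We now apply the isomorphism theorem a second time, to $\phi_1-q_1$ and $\phi_2-q_2$. Their sign clusters contain two independent critical loop soups, whose union is supercritical. Such a soup surrounds *every* point by short chains of loops at most scales, and this is a contradiction. With a single field the soup would be exactly critical, and no contradiction would arise.

Section 2 contains two estimates for free fields, and Section 3 describes the exploration. Theorem 1.1 is proved in Section 4, using three lemmas that are established in Section 5. Section 6 gives some consequences. We write $B(y,r)$ for the open Euclidean disc, and $c$ for positive absolute constants that may change between occurrences.

## 2. Estimates for free fields

Fix an even integer $R\ge20$ and let $Q=[-R,R]^2$. The cable graph $\mathcal G=\mathcal G_N$ is the union of the closed edges of $N^{-1}\mathbb Z^2$ that lie in $Q$. Distances are always Euclidean. Set
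$$\mathcal E(f)=\int_{\mathcal G}(f')^2,$$
where each edge is parametrized by $[0,1]$ for both the derivative and the integral. A continuous function is harmonic on an open subset of $\mathcal G$ if it is locally linear on edges and its outgoing derivatives at each vertex add up to zero. Brownian motion on $\mathcal G$, observed at successive distinct vertices, is simple random walk.

Call $F\subset\mathcal G$ a *boundary set* if it is compact, connected, and contains $\partial Q$. Let $G_F$ be the Green function of $\mathcal E$ with zero boundary values on $F$. The free field $\psi_F$ is the continuous centered Gaussian field with covariance $G_F$. It vanishes on $F$. For compact $S\subset\mathcal G\setminus F$ put
$$\operatorname{cap}_F(S)=\inf\{\mathcal E(f):\ f=1\text{ on }S,\ f=0\text{ on }F\}.$$

We use three known results.

**(M) Markov property** [15, Section 3]. Let $\phi=b+\psi_F$. Let $K\supset F$ be a random boundary set such that, for each open $U$, the event $\{K\subset U\}$ is determined by $\phi|_U$. Given $K$ and $\phi|_K$, the field $\phi$ has the law of $h+\psi_K$, where $h$ is the continuous function that equals $\phi$ on $K$ and is harmonic off $K$.

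For $b>0$ and open $V\supset F$, this applies to the closure of the set of points joined to $F$ by paths in $V\cap\{\phi>0\}$. Indeed, for open $U\supset F$, this closure lies in $U$ exactly when the one defined with $V\cap U$ in place of $V$ does.

**(I) Isomorphism theorem** [15, Theorem 1], [2, Section 2]. Let $b\ge0$. Take the loop soup of intensity $1/2$ for Brownian motion on $\mathcal G\setminus F$. Take also an independent Poisson process of excursions of this motion from $F$, normalized so that the mean number hitting a compact set $S$ is $b^2\operatorname{cap}_F(S)/2$. Then the set visited by the loops has the law of $\{\psi_F\ne0\}$. The set of points of $\mathcal G\setminus F$ visited by loops or excursions has the law of $\{b+\psi_F\ne0\}\setminus F$.

When $F=\partial Q$, recording only the complete edges crossed by the loops gives the random walk loop soup of intensity $1/2$ on the interior vertices.

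**(S) Supercritical soups** [20, Theorem 1.5]. In a planar Brownian loop soup of intensity greater than $1/2$ in a disc, almost surely any two loops are joined by a finite chain of loops in which consecutive loops intersect.

Our intensities are normalized as in (I). For the fact that the critical intensity of [20] is $1/2$ in this normalization, see [16].

The first estimate is a weak form of an identity of Lupu and Werner [17].

**Proposition 2.1.** *Let $F$ be a boundary set, let $b>0$, and let $K$ be the closure of the component of $\{b+\psi_F>0\}$ containing $F$. Suppose that $y$ is a vertex, $\operatorname{dist}(y,F)\ge t\ge8s$, and $sN$ exceeds an absolute constant. Then*
$$\mathbb P(K\cap B(y,s)\ne\emptyset)\le cb\,(\log(t/s))^{-1/2}.$$

**Proof.** Let $p$ be this probability and let $\Delta=G_F(y,y)-G_K(y,y)\geq 0$. For given $K$, the number $\Delta$ is the mean of $G_F(Y,y)$, where $Y$ is the point at which Brownian motion on $\mathcal G$ started at $y$ first hits $K$.

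Suppose $K$ meets $B(y,s)$. With probability at least $c$, the motion surrounds $B(y,s)$ before leaving $B(y,2s)$. Since $K$ is connected and contains $\partial Q$, we then have $Y\in B(y,2s)$. On that disc $G_F(\cdot,y)\ge c\log(t/s)$; see [12, Section 1.6]. Hence $\Delta\ge\Delta_0:=c\log(t/s)$.

Apply (M) to $\phi=b+\psi_F$. Since $h\ge0$, for $\lambda>0$ we have
$$e^{-\lambda b}=\mathbb E\,e^{-\lambda\phi(y)-\lambda^2G_F(y,y)/2}=\mathbb E\,e^{-\lambda h(y)-\lambda^2\Delta/2}\le1-p\,(1-e^{-\lambda^2\Delta_0/2}).$$
Take $\lambda=\Delta_0^{-1/2}$. $\square$

The second estimate says that large sign clusters keep away from the boundary, however rough it is. The device of testing clusters with independent excursions appears in [16].

**Proposition 2.2.** *Let $F$ be a boundary set. Suppose that $100s\le t\le u$, $B(v,2u)\subset Q$, and $sN$ exceeds an absolute constant. Consider the event that some path in $\overline{B(v,u)}\cap\{\psi_F\neq0\}$ goes from a point at distance at least $t$ from $F$ to a point at distance at most $s$ from $F$. Its probability is at most*
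$$c\,(u/t)^2(\log(t/s))^{-1/2}.$$

**Proof.** Let $p$ be the probability in question. Let $\gamma$ be such a path and $y$ a vertex nearest to its final point. Both $\gamma$ and $F$ meet $B(y,2s)$ and the complement of $B(y,t/2)$. So for each integer $j\in[2sN,tN/4]$, both meet the boundary of the square with center $y$ and side $2j/N$. This boundary is a circuit of $8j$ edges, and a function taking the values 0 and 1 on it has energy at least $1/(8j)$ there. The circuits are disjoint, so
$$\operatorname{cap}_F(\gamma)\ge\Lambda:=c\log(t/s).$$

Use (I) with $b=\Lambda^{-1/2}$. With probability $p$, the set visited by the loops contains such a path $\gamma$. Given the loops, an excursion hits $\gamma$ with probability at least $1-e^{-1/2}$. Therefore, with probability at least $p(1-e^{-1/2})$, the set $K$ of Proposition 2.1 contains a point of $\overline{B(v,u)}$ at distance at least $t$ from $F$.

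These points can be covered by $c(u/t)^2$ discs of radius $t/10$, centered at vertices whose distance from $F$ is at least $8t/10$. By Proposition 2.1, $K$ meets each disc with probability at most $cb$. Thus $p\le c(u/t)^2b$. $\square$

## 3. The exploration

Let $a>0$ and let $\phi_1,\phi_2$ be independent copies of $a+\psi_{\partial Q}$. Put $V_0=\{|y|>2\}$. For open $U\supset V_0$, let $K_i(U)$ be the closure of the set of points joined to $\partial Q$ by a path in $U\cap\{\phi_i>0\}$.

Fix $\rho\in(0,1)$ and define
$$V_{j+1}=V_j\cup\bigcup\big\{B(z,2\rho):\ z\in\rho\mathbb Z^2,\ B(z,\rho)\text{ meets both }K_1(V_j)\text{ and }K_2(V_j)\big\}.$$
This sequence stabilizes at a set $V$, which belongs to a finite list that does not depend on $N$. Write $K_i=K_i(V)$. For $z\in\rho\mathbb Z^2$ we have
$$B(z,\rho)\text{ meets both }K_1\text{ and }K_2\quad\Longrightarrow\quad B(z,2\rho)\subset V.\tag{3.1}$$

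Let $\mathcal F$ be the $\sigma$-field generated by $V$ and the pairs $(K_i,\phi_i|_{K_i})$. Let $h_i$ be the continuous function equal to $\phi_i$ on $K_i$ and harmonic elsewhere. Set
$$p(\rho,N)=\mathbb P\big(K_1\cap B(0,3/2)\ne\emptyset\big).$$

**Proposition 3.1.** *(a) Each point of $K_1\cap B(0,2)$ is within distance $3\rho$ of $K_2$, and the same holds with the indices exchanged.*

*(b) Given $\mathcal F$, the field $\phi_i$ has the law of $h_i+\psi_{K_i}$. Moreover, $h_i\ge0$ and $\mathbb E\,h_i(y)=a$.*

**Proof.** A point of $K_1\cap B(0,2)$ lies in the closure of one of the added discs $B(z,2\rho)$, and $B(z,\rho)$ meets $K_2$. This gives (a).

Fix a possible value $U$ of $V$. For $V_0\subset U'\subset U$, the set $K_i(U')$ is determined by $K_i(U)$ and the values of $\phi_i$ on it. With these data for $i=1,2$ we can run the recursion until it stabilizes or leaves $U$. They therefore determine the event $\{V=U\}$. Apply (M) to $K_i(U)$, use the independence of the fields, and sum over $U$. This gives the conditional law in (b), and hence the mean. Finally, $h_i\ge0$ because $\phi_i\ge0$ on $K_i$. $\square$

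A continuum common to two Brownian paths need not be common to their lattice approximations. This is why $K_1$ and $K_2$ are allowed to differ. To show that the exploration follows such a continuum, we need a standard property of Brownian paths; compare [6]. Say that two paths *intersect stably* if any two paths sufficiently close to them in the uniform norm intersect.

**Lemma 3.2.** *Let $W^1,\dots,W^m$ be independent planar Brownian motions. Almost surely the following holds. If $W^i_s=W^j_t$ with $(i,s)\ne(j,t)$, and the compact intervals $I,I'$ are neighborhoods of $s,t$ in $[0,\infty)$, then $W^i|_I$ and $W^j|_{I'}$ intersect stably.*

**Proof.** By shrinking the intervals, it is enough to treat fixed intervals with rational endpoints, with $I$ entirely to the left of $I'$ if $i=j$. Let $\sigma$ be the first time in $I'$ at which $W^j$ is in $W^i(I)$. Only the case $\sigma<\sup I'$ matters.

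Fix a path $\gamma$ on $[0,1]$ that starts at 0, goes around the annulus $\{1<|y|<2\}$, and crosses itself transversally to close the circuit. For some $\kappa>0$, every path within $2\kappa$ of $\gamma$ contains a closed path in this annulus winding around 0. By the strong Markov property, scaling, the support theorem and Blumenthal's law, there are arbitrarily small $r$ for which
$$r^{-1}(W^j_{\sigma+r^2u}-W^j_\sigma),\qquad 0\le u\le1,$$
is within $\kappa$ of $\gamma$. For such a small $r$, every path close to $W^j|_{I'}$ contains a circuit around $W^j_\sigma$ between radii $r$ and $2r$. Every path close to $W^i|_I$ crosses this annulus. $\square$

**Proposition 3.3.** *Suppose that for two independent planar Brownian motions and some $t$, the set $W^1[0,t]\cap W^2[0,t]$ contains a continuum with positive probability. Then for some $R$, and $a=1$,*
$$\inf_{\rho}\ \limsup_{N\to\infty}\ p(\rho,N)>0.$$

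**Proof.** *Step 1: a Brownian event.* A continuum contains arbitrarily small continua about each of its points. We may therefore assume that ours misses both starting points, and replace $[0,t]$ by $[s,t]$ for some $s>0$. By countability, translation and scaling, we may further assume that with positive probability it meets both $B(0,1)$ and $\{|y|>5\}$, while both sets $W^i[s,t]$ lie in the interior of $Q$, for a suitable $R$.

Let $S=[-R/2,R/2]^2$. Now take four independent Brownian motions $W^1,\widehat W^1,W^2,\widehat W^2$, started on $\partial S$ and stopped on $\partial Q$. Let $\Xi$ be the event that

1. the ranges of $W^1$ and $W^2$ contain a common continuum $C$ meeting $B(0,1)$ and $\{|y|>5\}$;
2. each $\widehat W^i$ stays in $V_0$ and contains a closed path in $\{3<|y|<5\}$ that winds around 0.

Brownian motion killed on $\partial Q$ has a positive density at time $s$. Hence $\mathbb P(\Xi)>0$, whatever the starting points on $\partial S$.

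*Step 2: coupling with the fields.* By (I), $\phi_i$ can be coupled with excursions from $\partial Q$ on which it has no zero, and so is positive. The number of these that hit $S$ is Poisson with mean at least $1/2$, as one sees by bounding the capacity from below using parallel segments. With probability at least some absolute $p_0>0$, both fields have two or more such excursions. Given their number, the excursions are i.i.d. After hitting $S$, each traces a simple random walk run until $\partial Q$.

Pass to a subsequence of $N$ along which the law of the hitting point converges. By the theorems of Donsker and Skorokhod, we can put everything on one space so that four linearly interpolated walks converge a.s., uniformly and together with their exit times, to the four motions of Step 1. Moreover, on an event $H_N$ that is independent of these motions and has probability at least $p_0$, the field $\phi_i$ is positive along the two walks with index $i$.

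Fix $\rho$. We claim that almost surely on $\Xi$, the set $K_1$ meets $B(0,3/2)$ for all large $N$ for which $H_N$ occurs. This gives $\limsup_Np(\rho,N)\ge p_0\mathbb P(\Xi)$, as required.

*Step 3: proof of the claim.* Suppose it fails along a subsequence. We may assume that $V$ is constant along this subsequence. Let $E_i$ be the union of the ranges of $W^i$ and $\widehat W^i$. An *arc* of $E_i$ will mean the image of a maximal time interval during which one of these two paths is in $V$. Let $P_i$ be the union of the arcs that are joined, by a finite chain of intersecting arcs of $E_i$, to an arc ending on $\partial Q$.

By Lemma 3.2, the walks reproduce any shortest such chain inside $V$ when $N$ is large. Thus
$$\operatorname{dist}(y,K_i)\to0\qquad\text{for each }y\in P_i.\tag{3.2}$$
Each arc is relatively closed in $V$. By uniform continuity, only finitely many arcs meet a given compact subset of $V$. So $P_i$ is relatively open and closed in $E_i\cap V$.

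The set $C$ contains a continuum $C'\subset\{|y|\ge3\}$ meeting both $\{|y|=3\}$ and $\{|y|>5\}$. It meets the range of $\widehat W^i$, which lies in $P_i$. Hence $C'\subset P_1\cap P_2$. It follows that $C^*=C\cap P_1\cap P_2$ is nonempty and relatively open in $C$.

If $y\in C^*$, choose $z\in\rho\mathbb Z^2$ with $y\in B(z,\rho)$. By (3.1) and (3.2), $B(y,\rho)\subset V$. The closure of $C^*$ therefore lies in $V$, and so $C^*$ is closed. Since $C$ is connected, $C^*=C$. Now (3.2), applied at a point of $C\cap B(0,1)$, gives a contradiction. $\square$

## 4. Proof of Theorem 1.1

The theorem will follow once we show that the exploration does not advance.

**Proposition 4.1.** *For every $R$ and $a$,*
$$\lim_{\rho\to0}\ \limsup_{N\to\infty}\ p(\rho,N)=0.$$

We first state three lemmas. Their proofs are in Section 5. With $L$ the constant of Lemma 4.2, let $\Omega(K,v,r,\delta)$ denote the component containing $v$ of
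$$\{y\in B(v,3Lr):\ \operatorname{dist}(y,K)>\delta r\}.$$

**Lemma 4.2.** *There are absolute constants $L\ge20$ and $\alpha>0$ with the following property. Let $O$ be a bounded simply connected domain, let $h_1,h_2\ge0$ be harmonic in $O$, and let $\Sigma\subset\partial O$ have positive harmonic measure. Then there are a point $x\in\Sigma$, reals $\xi_1,\xi_2$, a set $T\subset\mathbb N$ of lower density greater than $\alpha$, and points $v_k\in O$, $k\in T$, such that*
$$\operatorname{dist}(v_k,\partial O)\ge8\cdot2^{-k},\qquad|v_k-x|\le(L-3)2^{-k},\tag{4.1}$$
*and, for every $\delta\in(0,1)$ and $i=1,2$,*
$$\sup\{|h_i(y)-\xi_i|:\ y\in\Omega(\partial O,v_k,2^{-k},\delta)\}\to0\quad\text{as }k\to\infty\text{ in }T.\tag{4.2}$$

Let $z_k(x)$ be the lower left corner of the half-open dyadic square of side $2^{-k}$ containing $x$, and put
$$A_k(x)=\{y:\ 2\cdot2^{-k}<|y-z_k(x)|<L2^{-k}\}.$$
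An *$M$-net* in $A_k(x)$ is a connected union of at most $M$ loops, all contained in $A_k(x)$, which meets every disc of radius $2^{-k}$ contained in $A_k(x)$ and contains a closed path winding around $z_k(x)$. Fix an integer $k_0$ with $(L+2)2^{-k_0}\le1/2$.

**Lemma 4.3.** *There is an absolute constant $M$ such that the following holds for each $J$ and all $N\ge N(J)$. Consider the random walk loop soup of intensity 1 on the interior vertices of $\mathcal G_N$. Let $\mathcal B_J$ be the event that, for some $x\in B(0,2)$, at least $\alpha J/2$ of the annuli $A_k(x)$, $k_0\le k\le J$, contain no $M$-net. Then*
$$\mathbb P(\mathcal B_J)\le16\cdot2^{-J}.$$

**Lemma 4.4.** *There are $\delta,\varepsilon\in(0,1)$, depending only on $L$ and $M$, with the following property. Let $K\subset\mathbb R^2$ be closed, and suppose $\operatorname{dist}(v,K)\ge8r$ and $B(v,4Lr)\subset Q$. Let $N_n\to\infty$. For $i=1,2$, let $F_i^n$ be boundary sets in $\mathcal G_{N_n}$ such that*
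$$\operatorname{dist}(\cdot,F_i^n)\to\operatorname{dist}(\cdot,K)\quad\text{uniformly on }B(v,3Lr).$$
*Let $\Phi_i^n$ have the law of $g_i^n+\psi_{F_i^n}$, where $g_i^n$ is nonrandom, harmonic off $F_i^n$, and satisfies $|g_i^n|\le\varepsilon$ on $\mathcal G_{N_n}\cap\Omega(K,v,r,\delta)$.*

*Then, for all large $n$, the following event has probability at most $1/4$: some path in $\mathcal G_{N_n}\cap B(v,2Lr)$ from $B(v,r)$ to $K$ can be cut into at most $M$ consecutive pieces, each contained in $\{\Phi_1^n\ne0\}$ or in $\{\Phi_2^n\ne0\}$.*

**Proof of Proposition 4.1.** Suppose the assertion is false. Then there are $\theta>0$, $\rho_n\to0$ and $N_n\to\infty$ with $p(\rho_n,N_n)\ge\theta$. We may take $N_n\ge N(J)$ for all $J\le n$.

*Step 1: loop soups at rational levels.* For rational $q_i$, the field $\phi_i-q_i$ has, up to sign, the law of $|a-q_i|+\psi_{\partial Q}$. By (I), on an enlarged space there is a random walk loop soup $\mathcal L_i(q_i)$ of intensity $1/2$ whose loops lie in $\{\phi_i\ne q_i\}$. We carry out these enlargements independently for $i=1,2$. For each $q\in\mathbb Q^2$, the union
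$$\mathcal L(q)=\mathcal L_1(q_1)\cup\mathcal L_2(q_2)$$
is then a soup of intensity 1. Let $\mathcal B_J(q)$ be the event of Lemma 4.3 for this soup. Enumerate $\mathbb Q^2$ as $q^1,q^2,\dots$.

*Step 2: choosing outcomes of the exploration.* Consider the following $\mathcal F$-measurable conditions on the $n$th system.

(i) $K_1$ meets $B(0,3/2)$.

(ii) $K_1$ does not meet $B(0,s_0)$.

(iii) The average of $h_1+h_2$ over the vertices is at most $8a/\theta$.

(iv) $\mathbb P(\mathcal B_J(q^l)\mid\mathcal F)\le1/4$ whenever $J_0\le J\le n$ and $l\le J$.

By Proposition 2.1 we can fix $s_0>0$ so that (ii) fails with probability at most $\theta/4$ for large $n$. By Proposition 3.1(b), (iii) fails with probability at most $\theta/4$. By Lemma 4.3 and Markov's inequality, (iv) fails with probability at most $\sum_{J\ge J_0}64J2^{-J}$, which is below $\theta/4$ for a suitable $J_0$.

So for each large $n$, all four conditions hold together with positive probability. Fix one outcome $(K_1^n,K_2^n,h_1^n,h_2^n)$ of the exploration for which they hold, and write $\mathbb P_n$ for the corresponding conditional law. We choose it outside a null set, so that Proposition 3.1(b) and the inclusions of Step 1 hold under $\mathbb P_n$. From now on these sets and functions are deterministic.

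*Step 3: passing to a limit.* Along a subsequence, $K_i^n$ converges in the Hausdorff metric to a compact connected set $K_i^\infty\supset\partial Q$. By Proposition 3.1(a), the two limits agree in $B(0,2)$. Put
$$K=K_1^\infty\cup\{|y|\ge2\}.$$
This set is closed, connected and unbounded. By (ii) it does not contain 0. The component $O$ of its complement containing 0 is therefore bounded and simply connected.

By (i), $K$ meets $\overline{B(0,3/2)}$. A planar Brownian motion started at 0 surrounds this disc before leaving $B(0,2)$ with positive probability, and it must then hit $K$. Hence $\Sigma=\partial O\cap B(0,2)$ has positive harmonic measure.

On any compact subset of $O$, the functions $h_i^n$ are nonnegative and, for large $n$, discrete harmonic. By (iii), the Harnack inequality and the difference estimates [12, Section 1.7], a further subsequence converges locally uniformly in $O$ to harmonic functions $h_i^\infty\ge0$.

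*Step 4: the contradiction.* Apply Lemma 4.2 to $O,h_1^\infty,h_2^\infty,\Sigma$, obtaining $x,\xi_i,T,v_k$. Let $\delta,\varepsilon$ be as in Lemma 4.4, and choose $q=q^l$ with $|q_i-\xi_i|<\varepsilon/2$ for $i=1,2$.

Fix a large $k\in T$ and write $r=2^{-k}$, $v=v_k$. We check the hypotheses of Lemma 4.4 with $F_i^n=K_i^n$, $g_i^n=h_i^n-q_i$ and $\Phi_i^n=\phi_i-q_i$. The sets $K,K_1^\infty,K_2^\infty$ contain $x$ and agree in a neighborhood of $x$. For large $k$ their distance functions therefore agree on $B(v,3Lr)$, which gives the required convergence of distances. Also,
$$\Omega(K,v,r,\delta)=\Omega(\partial O,v,r,\delta),$$
and this set has compact closure in $O$. By (4.2), if $k$ is large then $|g_i^n|\le\varepsilon$ on it for all large $n$. So the lemma applies.

By (4.1),
$$B(v,r)\subset A_k(x)\subset B(v,2Lr).$$
An $M$-net of $\mathcal L(q)$ in $A_k(x)$ thus meets $B(v,r)$. It also meets $K$, because it surrounds $x$ and $K$ is connected and unbounded. A shortest chain of its loops from $B(v,r)$ to $K$ yields a path of the kind described in Lemma 4.4. After removing finitely many elements from $T$, we conclude that for each $k\in T$ and all large $n$,
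$$\mathbb P_n\big(\mathcal L(q)\text{ has an }M\text{-net in }A_k(x)\big)\le1/4.\tag{4.3}$$

Choose $J\ge\max(J_0,l)$ so large that $T\cap[k_0,J]$ has at least $\alpha J$ elements. Then choose $n\ge J$ so large that (4.3) holds for all these elements. By Markov's inequality, with $\mathbb P_n$-probability at least $1/2$, half or more of the corresponding annuli contain no $M$-net. Thus $\mathbb P_n(\mathcal B_J(q^l))\ge1/2$, which contradicts (iv). $\square$

**Proof of Theorem 1.1.** By Propositions 3.3 and 4.1, almost surely none of the compact sets $W^1[0,m]\cap W^2[0,m]$, $m\in\mathbb N$, contains a continuum. A nonempty compact metric space containing no continuum has topological dimension zero. So does a separable metric space that is a countable union of closed subsets of dimension zero. Both facts are in [10, Chapter II]. This proves the assertion about two paths.

Next, $\mathcal D_2$ is the countable union of the compact sets $W(I)\cap W(I')$, where $I,I'$ are compact intervals with rational endpoints and $\max I<\min I'$. Given $W|_I$, the position of $W$ at time $\min I'$ has a density. The law of $(W|_I,W|_{I'})$ is therefore absolutely continuous with respect to that of $(W^1|_I,W^2|_{I'})$, where $W^1,W^2$ are independent copies of $W$. Hence almost surely none of the sets $W(I)\cap W(I')$ contains a continuum, and the same two facts apply. $\square$

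## 5. Proofs of Lemmas 4.2–4.4

**Proof of Lemma 4.2.** We use the theorems of Fatou and Koebe; see [9, Chapter I]. Let $f$ map the unit disc conformally onto $O$. For almost every $\zeta$ on the unit circle, $f$ has a radial limit at $\zeta$, each nonnegative harmonic function $h_i\circ f$ has a finite nontangential limit $\xi_i$ at $\zeta$, and
$$\int_0^1|f'(t\zeta)|^2\,dt<\infty.\tag{5.1}$$
The last statement holds because $O$ has finite area. Since $\Sigma$ has positive harmonic measure, we can fix such a $\zeta$ for which the radial limit $x$ lies in $\Sigma$.

Let $t_j=1-2^{-j}$, $w_j=f(t_j\zeta)$ and $d_j=\operatorname{dist}(w_j,\partial O)$. By Koebe's theorems, $d_j$ is comparable to $2^{-j}|f'(t\zeta)|$ for $t\in[t_j,t_{j+1}]$, with absolute constants. Hence $d_{j+1}\ge cd_j$ and $|w_{j+1}-w_j|\le cd_j$. By (5.1), $\sum_j2^jd_j^2<\infty$, so $d_j\le2^{-j/2}$ for large $j$. Put
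$$s_j=\log_2(1/d_j)-j/4.$$
Then $s_j\ge j/4$ for large $j$, and $s_{j+1}\le s_j+c_0$ with $c_0$ absolute.

For large $l$, let $j(l)$ be the last $j$ with $s_j\le l(c_0+1)$. Then $j(l)$ is nondecreasing, tends to infinity, and satisfies
$$l(c_0+1)-c_0<s_{j(l)}\le l(c_0+1).$$
It follows that $d_{j(l+1)}<d_{j(l)}/2$, and that
$$\log_2(1/d_{j(l)})\le2s_{j(l)}\le2l(c_0+1).$$
Define the integer $k(l)$ by $8\cdot2^{-k(l)}\le d_{j(l)}<16\cdot2^{-k(l)}$. This sequence is strictly increasing, and $k(l)\le2l(c_0+1)+4$. Its range $T$ therefore has lower density greater than $\alpha:=1/(2c_0+3)$.

Set $v_{k(l)}=w_{j(l)}$. For $m\ge j=j(l)$ we have $s_m\ge s_j$, that is, $d_m\le2^{-(m-j)/4}d_j$. Thus
$$|x-w_j|\le c\sum_{m\ge j}d_m\le c_1d_j$$
with $c_1$ absolute. This proves (4.1) with $L=16c_1+20$.

Finally, let $r=2^{-k}$. The connected set $\Omega(\partial O,v_k,r,\delta)$ can be covered by $c(L/\delta)^2$ discs of radius $\delta r/4$ centered in it. The concentric discs of radius $\delta r$ lie in $O$, so each small disc has hyperbolic diameter at most $c$ in $O$. The hyperbolic diameter of the whole set is therefore bounded independently of $k$. For $k=k(l)$, its preimage under $f$ is within bounded hyperbolic distance of $t_{j(l)}\zeta$. These preimages tend to $\zeta$ within a fixed nontangential region, which gives (4.2). $\square$

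**Proof of Lemma 4.3.** Define $\eta>0$ by $\eta^{\alpha/(2k_0)}=1/16$. We first find $M$ such that any fixed annulus $A_k(x)$ under consideration contains an $M$-net with probability at least $1-\eta$ when $N$ is large.

Consider the Brownian loop soup of intensity 1 in $A=\{2<|y|<L\}$. Choose a closed polygon in $A$, with vertices $y_1,\dots,y_m$ indexed cyclically, that winds once around 0. Choose it so that the center of each unit disc contained in $A$ is within $1/2$ of a vertex, and each side $[y_j,y_{j+1}]$ lies in an open disc $B_j\subset A$.

Almost surely there is a loop $\ell_j$ in $B_{j-1}\cap B_j\cap B(y_j,1/2)$ for each $j$. By (S), a finite chain of loops in $B_j$ joins $\ell_j$ to $\ell_{j+1}$. Choose $M$ so that, with probability at least $1-\eta/2$, all this can be done with at most $M$ loops.

Any family of loops with these properties forms an $M$-net. Its union is connected and meets every unit disc in $A$. To find the closed path, pick a point on each $\ell_j$ and join successive points along the chains. Since the $B_j$ are convex, the resulting path is homotopic in $A$ to the polygon.

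These properties survive small uniform perturbations of the loops. This is clear for containment in open sets. As for the intersections, given their roots and durations the loops are independent Brownian bridges, and almost surely none passes through the root of another. Away from its final time, a bridge is absolutely continuous with respect to Brownian motion. Lemma 3.2 therefore shows that the intersections are stable.

By Lawler and Trujillo Ferreras [13], the random walk and Brownian soups can be coupled so that, with probability tending to 1, every Brownian loop in a given bounded region with duration above a given positive number is uniformly within $o(1)$ of a random walk loop, after a linear change of time. The Brownian soup is invariant under translation and scaling, so the same $M$ works for every annulus. This proves our first assertion.

For $k\ge k_0$ we have
$$A_k(x)\subset B(x,(L+2)2^{-k})\setminus B(x,2^{-k-1}).$$
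So the annuli about $x$ whose indices lie in one residue class modulo $k_0$ are disjoint, and the soups inside them are independent. As $x$ ranges over $B(0,2)$, the sequence $(A_k(x))_{k_0\le k\le J}$ takes at most $16\cdot4^J$ values. On $\mathcal B_J$, for one of these sequences, there is a set of at least $\alpha J/(2k_0)$ indices in one residue class whose annuli contain no $M$-net. There are at most $2^J$ sets of indices. Hence, for $N$ large,
$$\mathbb P(\mathcal B_J)\le16\cdot4^J\cdot2^J\,\eta^{\alpha J/(2k_0)}=16\cdot2^{-J}.\qquad\square$$

**Proof of Lemma 4.4.** Choose $1=\beta_0>\beta_1>\cdots>\beta_M>0$ successively, with $\beta_{j+1}\le\beta_j/400$, so that the bound of Proposition 2.2 is at most $1/(16M)$ when
$$u=2Lr,\qquad t=\beta_jr/2,\qquad s=2\beta_{j+1}r.$$
These numbers depend only on $L$ and $M$. Set $\delta=\beta_M/4$, and let $\Omega'$ be the component containing $v$ of
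$$\{y\in\overline{B(v,2Lr)}:\ \operatorname{dist}(y,K)\ge\beta_Mr\}.$$

Say that a function $\Phi$ on $\mathcal G_{N_n}$ has a *crossing* if, for some $j<M$, there is a path in $\Omega'\cap\{\Phi\ne0\}$ from distance $\beta_jr$ to distance $\beta_{j+1}r$ from $K$.

Take a path as in the statement of the lemma. It starts at distance at least $7r$ from $K$. Let $\tau_j$ be the first time that its distance from $K$ is $\beta_jr$. Up to time $\tau_M$ it lies in $\Omega'$. There are $M+1$ times $\tau_j$ and at most $M$ pieces, so two consecutive times belong to one piece. Therefore $\Phi_1^n$ or $\Phi_2^n$ has a crossing. It suffices to show that each has a crossing with probability at most $1/8$.

Fix $i$ and write $F=F_i^n$, $g=g_i^n$, $N=N_n$. For large $n$, a path realizing a crossing goes from distance at least $\beta_jr/2$ to distance at most $2\beta_{j+1}r$ from $F$. By Proposition 2.2,
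$$\mathbb P(\psi_F\text{ has a crossing})\le1/16.\tag{5.2}$$

Let
$$\chi(y)=\big(1-\operatorname{dist}(y,\Omega')/(\delta r)\big)^+.$$
The support of $\chi$ lies in $\Omega(K,v,r,\delta)$ and, for large $n$, is disjoint from $F$. Since $g$ is harmonic off $F$, we have $\int g'(\chi^2g)'=0$. Consequently
$$\mathcal E(\chi g)=\int_{\mathcal G}g^2(\chi')^2\le c\,\varepsilon^2(LrN)^2(\delta rN)^{-2}=c\,(\varepsilon L/\delta)^2.$$
By the Cameron–Martin formula and Pinsker's inequality, the laws of $\psi_F+\chi g$ and $\psi_F$ differ in total variation by at most $\frac12\mathcal E(\chi g)^{1/2}$. Choose $\varepsilon$, depending only on $L$ and $\delta$, so that this is at most $1/16$.

Crossings depend only on the values in $\Omega'$, where $\chi=1$. Together with (5.2), this shows that $\psi_F+g$ has a crossing with probability at most $1/8$. $\square$

## 6. Other results

*A. Shifted intersections.* The local times in [4] and [5] depend on displacements $x=(x_2,\dots,x_k)$ and measure the times at which $W_{t_i}-W_{t_{i-1}}=x_i$. For each fixed $x$, the set of corresponding points $W_{t_1}$ is almost surely totally disconnected. It is contained in the union of the sets $W(I)\cap(W(I')-x_2)$, and the proof of Theorem 1.1 applies to these with $W^2$ started at $W_0-x_2$.

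*B. Random walks.* The following applies in particular to the walks studied in [5].

**Corollary 6.1.** *Let $X_n$ be a random walk in $\mathbb Z^2$ whose steps have mean zero and identity covariance. Let $\theta>0$ and $m_n=o(\sqrt n)$. Form a graph on*
$$\{X_i:\ X_i=X_j\text{ for some }j\text{ with }i+\theta n\le j\le n\}$$
*by joining points at distance at most $m_n$. Then the largest Euclidean diameter of a component, divided by $\sqrt n$, tends to 0 in probability.*

**Proof.** Realize the rescaled walks so that they converge uniformly on $[0,1]$ to $W$, a.s. Suppose that along a subsequence there are components of diameter at least $\varepsilon\sqrt n$. After rescaling, a further subsequence converges in the Hausdorff metric. The limit has diameter at least $\varepsilon$, and it is connected because $m_n/\sqrt n\to0$. Each of its points is of the form $W_s=W_t$ with $t-s\ge\theta$. By Theorem 1.1 this has probability zero. $\square$

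The same proof applies to the intersection of the ranges of two independent walks.

*C. Two-component free fields.* For every $a>0$, the probability that a path in $\{\phi_1>0,\ \phi_2>0\}$ joins $\partial Q$ to $B(0,1)$ tends to 0 as $N\to\infty$. Indeed, such a path cannot leave $V$: its first point outside $V$ would lie in $K_1\cap K_2$, and hence in $V$ by (3.1). The probability is therefore at most $p(\rho,N)$ for every $\rho$, and Proposition 4.1 applies. For a single field, the corresponding probability stays bounded below, by (I). Our argument uses compactness and gives no rate of convergence, either here or in Corollary 6.1.
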